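# Sharp bounds for the Hodge numbers of elliptic Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *Calabi–Yau threefold* is a smooth complex projective threefold $X$ with $K_X\sim0$ and $H^1(\mathcal O_X)=0$. Its Euler number is $\chi=2(h^{1,1}-h^{2,1})$. We call $X$ *elliptic* if it has a morphism onto a normal surface whose general fibre is a connected curve of genus one. We assume neither a section nor flatness, and we allow multiple fibres.

**Theorem.** *Every elliptic Calabi–Yau threefold satisfies*
$$h^{1,1}\le491,\qquad h^{2,1}\le491,\qquad -960\le\chi\le960 .$$
*If $h^{1,1}>480$, then $(h^{1,1},h^{2,1})=(491,11)$, and $X$ is birational to a threefold*
$$y^2=x^3+t^4F(t)z^4x+z^5\big(t^{24}+t^5H(t)z+z^2\big),\tag{$\star$}$$
*with $\deg F\le4$, $\deg H\le7$ and $H(0)\ne0$.*

All four bounds are attained. The general Weierstrass model over $\mathbb F_{12}$ has a Calabi–Yau resolution with Hodge numbers $(11,491)$. The general member of $(\star)$ has one with Hodge numbers $(491,11)$ [AM, CPR]. These are also the extreme values in the Kreuzer–Skarke list [KS].

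**Previous results.** Grassi described the base surfaces of minimal elliptic threefolds [G1, G2]. Building on her work, Gross proved that elliptic Calabi–Yau threefolds are birationally bounded [Gr]. Filipazzi, Hacon and Svaldi proved that they are bounded [FHS]. These theorems give no numerical bounds, and an earlier bound on $\chi$ claimed by Hunt is regarded as incomplete [EFGMS, §1.1]. The known explicit results are the following.

- Taylor obtained $h^{2,1}\le491$ for fibrations with a section by counting Weierstrass parameters [T].
- Birkar and Lee bounded the Picard number of the base by $568$ [BL].
- The Mordell–Weil rank is at most $28$ [GMPSW].
- Kim, Vafa and Xu derived $h^{1,1}\le491$ from physical hypotheses, including the completeness of the classification of six-dimensional superconformal and little string theories [KVX].

See [L] for a recent survey.

**What is new.** We prove $h^{1,1}\le491$ unconditionally, together with $\chi\le960$ and the classification of the case $h^{1,1}>480$. The bounds $h^{2,1}\le 491$ and $\chi\ge-960$ come from extending Taylor's argument to fibrations without a section. We do not prove the conjectured bound $194$ for the Picard number of the base.

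**Method.** We pass to the Jacobian, fibre it by K3 surfaces over $\mathbb P^1$, and count the components $n_s$ of each fibre. A Borcherds product assigns to each fibre a share $b_s\ge0$, with $\sum b_s=2$. We prove that $n_s-1\le220\,b_s$ except for four kinds of fibre, and we treat those directly.

## 2. Weierstrass models and the bound on $h^{2,1}$

Given a rational top form $\Omega$ and a divisorial valuation $v$, put $A(v)=1+\operatorname{ord}_v\Omega$, computed on a model where $v$ is a divisor. Extend $A$ homogeneously to multiples of $v$. Call $v$ *crepant* if $A(v)=1$. For the volume form of $X$, the crepant valuations are exactly the prime divisors of $X$.

Let $X\to S$ be the fibration. Let $y^2=x^3+fx+g$ be its Jacobian over $\mathbb C(S)$, and put $\Delta=4f^3+27g^2$. The volume form of $X$ corresponds to a form $\Omega=\vartheta\wedge dx/y$ on the Jacobian, where $\vartheta$ is a rational 2-form on $S$. A multisection gives a dominant rational map from $X$ to the Jacobian. This map pulls $\Omega$ back to a nonzero multiple of the volume form.

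For a divisorial valuation $w$ of $\mathbb C(S)$, put
$$a(w)=1+\operatorname{ord}_w\vartheta-\min\big(w(f)/4,\ w(g)/6\big).$$
Apply Kodaira's canonical bundle formula to the minimal regular models over $\mathcal O_w$. For the Jacobian, the divisor of $\Omega$ is $\lceil a(w)\rceil-1$ times the fibre. For $X$ it is $\lceil a(w)\rceil-1/\mu$ times the fibre, where $\mu$ is the multiplicity of that fibre. Only type $\mathrm I_n$ allows $\mu>1$.

Hence $a(w)>0$ for every $w$. The Jacobian has crepant valuations over $w$ exactly when $a(w)\le1$. The threefold $X$ has them exactly when $a(w)\le1$ and $\mu=1$. In both cases they are the components, over the residue field, of the Kodaira fibre:

| $a(w)$ | 1/6 | 1/4 | 1/3 | 1/2 | 2/3 | 3/4 | 5/6 | 1 |
|---|---|---|---|---|---|---|---|---|
| type | II\* | III\* | IV\* | $\mathrm I_n^*$ | IV | III | II | $\mathrm I_n$ |
| components, at most | 9 | 8 | 7 | $n+5$ | 3 | 2 | 1 | $\max(1,n)$ |

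A non-split $\mathrm I_n$ has at most $n/2+1$ components.

Call a smooth projective model $B$ of $S$ *good* if all its curves have $a(w)\le1$. On any smooth model,
$$-K_B\sim_{\mathbb Q}\sum_{w\subset B}(1-a(w))\,w+M_B,\tag{1}$$
where $12M_B$ is the moving part of the pencil $\langle f^3,g^2\rangle$. In particular $M_B$ is nef. Every curve of $S$ lies under a divisor of $X$. So by (1) and the negativity lemma, the minimal resolution $\tilde S$ is good.

On a good model, $f$ and $g$ are sections of $-4K_B$ and $-6K_B$. They define a Weierstrass threefold $W$ with canonical singularities and $K_W\sim0$. Since $p_g(B)=q(B)=0$, the surface $B$ is rational or Enriques. In the Enriques case $W=(\mathrm{K3}\times E)/\pm1$, with Hodge numbers $(11,11)$.

Let $J$ be a $\mathbb Q$-factorial terminalization of $W$. Its prime divisors are the crepant valuations of the Jacobian.

**Lemma 2.1.** $h^{1,1}(X)\le\rho(J)$.

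*Proof.* Let $n_w$ be the number of crepant valuations over $w$. For both $X$ and $J$, restricting divisor classes to the generic fibre gives
$$\rho=\operatorname{rk}\operatorname{Pic}(\text{generic fibre})+\rho(\tilde S)+\sum_{w\subset\tilde S}(n_w-1)+\sum_{w\not\subset\tilde S}n_w.\tag{2}$$
The first terms agree, so it suffices to prove $n_w(X)\le n_w(J)$. We may assume $\mu=1$.

The two Galois actions on the affine Dynkin diagram then differ by translations. Translations act on the finite root space through the Weyl group. If a vector is invariant for $X$, its dominant Weyl conjugate is invariant for $J$. So the invariant subspace for $X$ has no larger dimension than the one for $J$. The number of orbits of components is that dimension plus one. ∎

**Proposition 2.2.** $h^{2,1}(X)\le491$ *and* $\chi(X)\ge-960$.

*Proof.* Every small deformation $X'$ of $X$ is elliptic [Ko2]. Contract its surface $\tilde S$ to a minimal surface $B$. This gives a Weierstrass model $W$ dominated by $X'$.

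The group $\operatorname{Aut}B\times\mathbb G_m$ acts on the relevant pairs $(f,g)$ with finite stabilizers, because $W$ is not uniruled. So for $B=\mathbb F_e$ these models depend on at most
$$\sum_{|i|\le4}(9+ei)_++\sum_{|i|\le6}(13+ei)_+-\dim\operatorname{Aut}\mathbb F_e-1$$
parameters. Positivity of $a$ on the negative section forces $e\le12$. The count is $491$ for $e=12$ and at most $462$ for $e\le11$. It is $272$ for $\mathbb P^2$ and $11$ for Enriques surfaces.

The period point of $X'$ in $\mathbb P H^3(X,\mathbb C)$ is the image of the period point of a resolution of $W$ under a $\mathbb Q$-linear map. There are countably many such maps. By local Torelli and Baire's theorem, $h^{2,1}(X)\le491$. Moreover, if $h^{2,1}(X)>462$, then $e=12$ for some $X'$.

It remains to show that $h^{1,1}(X')\ge11$ in this last case. The negative section $w_0$ has type II\*, so $n_{w_0}=9$. By (2), $h^{1,1}(X')\ge11$ unless $\operatorname{Cl}(S)$ has rank one and $n_w=0$ for every exceptional curve $w$ of $\tilde S\to S$. Such curves have $\mu>1$, hence $a(w)=1$. They also have $K_{\tilde S}\cdot w\ge0$, so by (1) they miss $w_0$. Together with $w_0$ they would span a negative definite lattice of rank $\rho(\tilde S)$, which is impossible. ∎

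Suppose $w$ is exceptional over a good model and $a(w)\le1$. Then the blow-up of its centre is again good, because a boundary of multiplicity less than one at a smooth surface point is terminal. So there is a unique maximal good model $B_{\max}$.

If $B_{\max}=\mathbb P^2$, then $\rho(J)\le2+36+28$ by (2), since $\deg\Delta=36$ and the Mordell–Weil rank is at most $28$. If $B_{\max}$ is Enriques, then $\rho(J)=11$. **From now on we assume that some $\mathbb F_e$ is a good model.**

## 3. The K3 pencil and its fibres

The ruling of $\mathbb F_e$ gives a smooth elliptic K3 surface $Y$ over $\mathbb C(\mathbb P^1)$. Let $n_s\ge1$ be the number of crepant valuations over $s\in\mathbb P^1$. Then
$$\rho(J)=1+\rho(Y)+\sum_s(n_s-1).\tag{3}$$
Let $\bar Y$ be the geometric generic fibre, and let $R$ be the root system of its reducible elliptic fibres.

**Lemma 3.1.** *After changing the elliptic fibration of $Y$, we may assume that $R$ has no component $D_m$ with $m\ge11$.*

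*Proof.* Such a component is unique, hence Galois stable. So $\operatorname{Pic}Y$ contains $U\oplus D_{m-1}$, which contains $U\oplus D_{10}\cong U\oplus E_8\oplus A_1^2$. The Galois-invariant part of the Weyl group moves an isotropic generator of this last $U$ into the nef cone [BLvL]. We obtain an elliptic fibration over $\mathbb C(\mathbb P^1)$ with a section and a II\* fibre. Its other reducible fibres have total rank at most $10$.

Over each $s$ there is a crepant valuation of multiplicity one, namely the identity component over the fibre of $\mathbb F_e$. The restrictions of these valuations to the new base field are the fibres of a good Hirzebruch model. ∎

This change does not affect (3). We make it only when such a component is present.

### The tree

Fix $s$ and a local parameter $t$, and write $n=n_s$. Arrange that $\Omega=dt\wedge\omega$ with $\omega=dz\wedge dx/y$.

Let $\mathcal T$ be the tree of discs $\xi=\{\operatorname{val}(z-z_0)\ge r\}$, with $r\in\mathbb Q$, over the Puiseux field. Here $\operatorname{val}t=1$, and nested discs are at distance $|r-r'|$. Let $v_\xi$ be the Gauss valuation of $\xi$. We use the following standard facts.

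- Galois orbits in $\mathcal T$ correspond to divisorial valuations $w=mv_\xi$ with $w(t)=m>0$. We call $m$ the *multiplicity* of $\xi$.
- The points whose multiplicity divides $m$ are the nodes of a subtree with edges of length $1/m$. A *vertex* means a point of multiplicity one.
- The vertices span the Galois-fixed subtree. At a fixed point of multiplicity $m$, Galois acts on the $\mathbb P^1$ of directions by a rotation of order $m$.

Put
$$\alpha(\xi)=1+r-\min\big(v_\xi f/4,\ v_\xi g/6\big),\qquad p(\xi)=v_\xi\Delta-\min(3v_\xi f,\ 2v_\xi g).$$
Then $a(w)=m\alpha(\xi)$, and the subscript of a fibre of type $\mathrm I$ or $\mathrm I^*$ over $w$ is $mp(\xi)$.

Rescaling and reducing $(f,g)$ at $\xi$ gives binary forms $(\bar f,\bar g)\neq(0,0)$ of degrees $8$ and $12$. If $p(\xi)>0$, then $(\bar f,\bar g)=(-3q^2,2q^3)$ for a quartic $q$.

For a direction at $\xi$, let $\nu$ be the number of roots of $\Delta$ lying in it, and let $\gamma=\min(3\operatorname{ord}\bar f,2\operatorname{ord}\bar g)$. Equivalently, $\gamma$ counts the roots in that direction of a general member of $\langle f^3,g^2\rangle$. The slopes in that direction are
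$$\alpha'=1-\gamma/12,\qquad p'=\nu-\gamma.\tag{4}$$
Summing over the directions at $\xi$ gives $\sum\gamma\le24$ and $\sum\nu=24$.

Thus $\alpha$ is convex along paths, and its positive slopes are at least $1/6$. It attains its minimum $c\in(0,1]$ on a segment $I$ of finite length $L\ge0$. We distinguish four types of fibre (compare [ABE]):

| | $p=0$ on $I$ | $p\not\equiv0$ on $I$ |
|---|---|---|
| $L=0$ | type I | type IIb; put $\ell=p/2$ |
| $L>0$ | type IIa; put $\ell=L$ | type III |

In type III, (4) shows that $p$ is concave on $I$, with integer slopes of absolute value at most $12$. Put $P=\max_Ip$ and $\mathcal A=\int_Ip$.

### Equivariant models

Put $t=u^M$ with $M$ sufficiently divisible. Let $G$ be the group generated by $\sigma:u\mapsto e^{2\pi i/M}u$. Put $\omega'=t^{1-c}\omega$, so that $\sigma^*\omega'=e^{-2\pi ic}\omega'$. Let $N$ be the denominator of $c$. If $A'$ denotes the function $A$ for the form $(du/u)\wedge\omega'$, then
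$$A(v)=c\,v(t)+A'(v).\tag{5}$$
In types I and II we construct a $G$-equivariant model near $u=0$ whose relative dualizing sheaf is generated by $\omega'$.

*Type I.* Rescale at the point $I$. Every direction has $\gamma<12$, so the special fibre $V$ is a Weierstrass K3 surface with Du Val singularities.

*Type IIa.* Degenerate the $z$-line to two lines, corresponding to the ends of $I$, by $zz'=u^{M\ell}$. The Weierstrass model has special fibre $V_0\cup_EV_1$. Here $V_0,V_1$ are rational elliptic surfaces with Du Val singularities, and $E$ is a smooth fibre of each.

*Type IIb* (compare [CDW]). The quartic $q$ has simple roots. Translate $x$ to obtain
$$y^2=x^3+qx^2+u^\kappa Bx+u^{2\kappa}C,\qquad(\bar B,\bar C)\ne(0,0).$$
If $\bar B^2=4\bar q\bar C$, then $\bar q$ divides $\bar B$, and translating $x$ by $-u^\kappa\bar B/2\bar q$ increases $\kappa$. These translations are equivariant. Since $u^{2\kappa}$ divides $\Delta$, the process stops, and then $\kappa=M\ell$. Put $\eta=y/x$, so that
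$$\eta^2=x+q+Bx'+Cx'^2,\qquad xx'=u^{M\ell}.$$
After compactifying, the special fibre is $V_0\cup_EV_1$, where $E$ is the curve $\eta^2=\bar q$. The surface $V_0$ is a $\mathbb P^1$-bundle. The surface $V_1$ is a normal Gorenstein conic bundle, so its singularities are Du Val. Their minimal resolutions have Euler numbers $4$ and $20$.

In both cases of type II, the two resolved surfaces $\tilde V_i$ have Euler numbers adding up to $24$. The total space has transversal $A_{M\ell-1}$ singularities along $E$. Resolving them inserts a chain of $M\ell-1$ elliptic ruled surfaces. Taking the residue of $\omega'$ on $E$ shows that $N\in\{1,2,3,4,6\}$.

## 4. The global identity

The periods of $Y$ lie in the domain of the lattice $II_{2,18}=U^\perp$. We use three known results.

**(A)** [Bo, Theorem 10.1, applied to $E_4/\Delta$.] There is a holomorphic modular form $\Psi$ of weight $132$, with a finite character, for $O^+(II_{2,18})$. It vanishes simply on the mirrors of the roots, and nowhere else.

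**(B)** [V] The reflection chamber of $II_{1,17}$ has finite volume and a Weyl vector $\varrho$ with $\varrho^2=620$. It has two cusps, $\tilde E_8\tilde E_8$ and $\tilde D_{16}$. Both have Coxeter number $30$. Hence $(\varrho,\epsilon)\ge30$ for every nonzero isotropic lattice vector $\epsilon$ in the closed positive cone.

**(C)** [FS] Consider a Kulikov degeneration of type II or III with parameter $u$. There is a primitive isotropic class $\epsilon_0$ on which the period of a generating 2-form has a nonzero limit. In the associated tube domain, the period is $\lambda_u\log u/2\pi i$ plus a holomorphic function, for a vector $\lambda_u\in\epsilon_0^\perp/\epsilon_0$. In type II, $\lambda_u$ is a primitive isotropic vector times the number of double curves. In type III, $\epsilon_0$ is the vanishing torus, and the number of components is $\lambda_u^2/2+2$.

Following [BKPS], let $\Psi_R$ be the restriction to $R^\perp$ of $\Psi(\omega)/\prod_{\beta\in R^+}(\beta,\omega)$. Its weight is
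$$k=132+|R|/2.$$
It does not vanish identically on our family, and it is monodromy invariant up to a finite character. Define
$$d_s=\tfrac1k\operatorname{ord}_t\Psi_R(\omega'),\qquad b_s=1-c_s+d_s=\tfrac1k\operatorname{ord}_t\Psi_R(\omega).$$
Lemma 4.1 will show that these orders exist and that $d_s\ge0$. The forms $\omega=\Omega/dt$ generate a line bundle of degree $2$ on $\mathbb P^1$. Therefore
$$\sum_sb_s=2.\tag{6}$$
In particular $d_s\le1+c_s$.

The local monodromy on the transcendental lattice has an eigenvalue of order $N$, so $\rho(\bar Y)\le22-\varphi(N)$. A type II fibre forces $\rho(\bar Y)\le18$, and a type III fibre forces $\rho(\bar Y)\le19$. In these two cases, Lemma 3.1 shows that every component of $R$ other than $E_8$ has Coxeter number at most $18$. A root system of rank at most $8$ other than $E_8$ has at most $128$ roots. This gives the following bounds.

- If a type III fibre occurs, then $k\le373$.
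- If a type II fibre occurs, then either $R=E_8^2$ and $k=372$, or $k\le316$.
- If a type IIb fibre occurs, then $g$ has no root of multiplicity above three. So $R$ contains no $E_8$, and $k\le276$.

**Lemma 4.1.** *We always have $d\ge0$. In type II, $30\ell\le kd$. In type III, $c\in\{\frac12,1\}$ and*
$$2\mathcal A\le82.5\,d^2,\qquad L<16d,\qquad P<35d.$$

*Proof.* In type I the periods of $\omega'$ converge inside the period domain, so $d\ge0$. In the other types, $\omega'$ generates the dualizing sheaf of a Kulikov model over the $u$-disc. Put $\lambda=\lambda_u/M\in II_{1,17}\otimes\mathbb Q$, and choose a chamber whose closure contains $\lambda$.

*Step 1: $kd\ge(\varrho,\lambda)$.* The Fourier expansion of $\Psi$ is anti-invariant under the Weyl group. So each exponent is conjugate to $\varrho$ plus a vector of the closed chamber. Its pairing with $\lambda$ is therefore at least $(\varrho,\lambda)$.

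Up to a nonzero constant, $\Psi_R$ is obtained by applying $\prod_{\beta\in R^+}\partial_\beta$ to $\Psi$ and restricting. This introduces no new exponents, so $kd\ge(\varrho,\lambda)$. In type II, (B) and (C) now give $kd\ge30\ell$.

From now on we are in type III. Monodromy sends $\epsilon_0$ to $\pm\epsilon_0$, so $c\in\{\frac12,1\}$.

*Step 2: the area.* The components of the Kulikov model lie over the points of $I$ whose multiplicity divides $M$. There are $Mp(\xi)$ of them over each such interior point. Their number is thus $M^2\mathcal A+O(M)$, and letting $M$ grow gives $\lambda^2=2\mathcal A$.

The roots of $R$ are orthogonal to $\lambda$, and $\varrho$ pairs to at least $1$ with each simple root of $R$. So the projection of $\varrho$ to the span of $R$ is at least as long as the Weyl vector $\varrho_R$. Hence
$$(\varrho,\lambda)^2/\lambda^2\ge620+|\varrho_R^2|=|\varrho_{R+E_8}^2|.$$
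The system $R+E_8$ has rank at most $25$ and has $r=2k-24\ge240$ roots. If its components have ranks $l_i$ and Coxeter numbers $h_i$, then Cauchy–Schwarz gives
$$|\varrho_{R+E_8}^2|=\sum l_ih_i(h_i+1)/12\ge r(r+25)/300.$$
Therefore $\lambda^2\le75\frac{(r+24)^2}{r(r+25)}d^2\le82.5\,d^2$.

*Step 3: two isotropic classes.* Let $\epsilon$ be an isotropic lattice vector with $(\lambda,\epsilon)>0$. Then $\lambda-\frac{\lambda^2}{2(\lambda,\epsilon)}\epsilon$ lies in the closed positive cone. Pairing it with $\varrho$ and using $k\le373$ gives
$$\mathcal A/(\lambda,\epsilon)\le kd/30\le12.5\,d.\tag{7}$$

Take $t$ small and positive, and choose $z$ so that $I$ corresponds to the annulus $t^L\le|z|\le1$. Where $p>0$, the elliptic fibres are close to nodal curves. Sweeping their vanishing cycle over a circle in the annulus gives $\epsilon_0$. For $\epsilon\perp\epsilon_0$, the ratio of the periods over $\epsilon$ and $\epsilon_0$ is asymptotic to $(\lambda,\epsilon)\log t/2\pi i$.

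Suppose $p$ is constant on a subinterval, where it necessarily equals $P$. Over a circle there the elliptic fibration has trivial monodromy, so we can sweep the other cycle of the fibre. This gives an isotropic class $\epsilon\perp\epsilon_0$ with $(\lambda,\epsilon)=P$.

Suppose instead that $p>0$ at both ends of $I$. Then $q$ has two simple roots at each end. Sweep the vanishing cycle over a loop that encloses one of these roots at each end. The result is a torus. It is isotropic and orthogonal to $\epsilon_0$, because both tori sweep the same fibre cycle. The period of the vanishing cycle is asymptotic to a constant times $(f/g)^{1/2}$, which is proportional to $1/z$ inside the annulus. The loop crosses the annulus twice, so $(\lambda,\epsilon)=2L$.

*Step 4: the length.* Concavity gives $LP\le2\mathcal A$. Nonzero slopes of $p$ have absolute value at least one, so $\mathcal A\ge P(L-P)$.

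If $p$ has no flat part, then $L\le2P$, so $L\le2\sqrt{\mathcal A}<13d$. Otherwise put $y=\mathcal A/P$. Then $y\le12.5d$ by (7), and $L\le\min(2y,\ y+\mathcal A/y)$. This minimum increases with $y$, so $L\le(12.5+3.3)d$.

*Step 5: the height.* If $p$ vanishes at an end, then $P\le12L$, so $P\le\sqrt{24\mathcal A}<32d$. Otherwise put $y=\mathcal A/L$. Then $y\le25d$ by (7). Since $|p'|\le12$, we have $P\le\min(2y,\ y+6\mathcal A/y)\le(25+9.9)d$. ∎

## 5. Counting crepant valuations by fixed points

Let $\mathcal Y$ be an invariant open subset of one of the models of §3. Assume that its special fibre $V$ is normal, with Du Val singularities. It need not be compact or connected. Let $\tilde V$ be its minimal resolution.

Along a component of its fixed locus, an element of $G$ multiplies suitable local coordinates by $e^{2\pi i\kappa_1}$ and $e^{2\pi i\kappa_2}$, with $0\le\kappa_i<1$. The *age* of the component is $\kappa_1+\kappa_2$. A *sector* is a pair $(j,Q)$, where $1\le j\le1/c$ and $Q$ is a $G$-orbit of components of $\tilde V^{\sigma^j}$ of age $1-jc$.

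**Lemma 5.1.** *The number of crepant valuations over $s$ whose lifts have a centre on $V$ is at most the number of sectors.*

*Proof.* First consider the product $V\times\mathbb A^1$, where we argue as in [IR]. Let $v$ be crepant with $v(t)=j$, and extend $v$ to the $G$-cover. By (5), $A'(v)=1-jc<1$.

The distinguished generator of the inertia group multiplies the leading term of a function $\phi$ by $e^{2\pi iv(\phi)}$. Since $v(u)=j/M$, this generator is $\sigma^j$. So the centre of $v$ lies on a component $Q$ of $\tilde V^{\sigma^j}$, and eigencoordinates satisfy $v(x_i)\ge\kappa_i$. Now
$$1>A'(v)\ge v(x_1)+v(x_2)\ge\kappa_1+\kappa_2,\qquad A'(v)\equiv\kappa_1+\kappa_2\pmod{\mathbb Z}.$$
The last two inequalities are therefore equalities. So $v$ is the monomial valuation along $Q$ with weights $(\kappa_1,\kappa_2,j/M)$, and it is determined by its sector.

In general we degenerate to the product. Crepant components of $V/G$ correspond to the sectors of age zero. Let $E_1,\dots,E_l$ be the remaining valuations to be counted. Substitute $u=\theta u'$, with $G$ acting trivially on $\theta$, and put
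$$\mathcal Z=(\mathcal Y\times_{\mathbb A^1_u}\mathbb A^2_{\theta,u'})/G,\qquad\mathcal B=\{u'=0\}_{\rm red},\qquad Z_0=\{\theta=0\}=(V\times\mathbb A^1)/G.$$
By inversion of adjunction, $(\mathcal Z,Z_0+\mathcal B)$ is log canonical. It becomes purely log terminal when the coefficient of $\mathcal B$ is lowered slightly.

The divisors $\mathcal E_i=E_i\times\mathbb G_m$ have log discrepancy $A'(E_i)<1$. By [BCHM, Corollary 1.4.3], there is a projective birational $\mathbb Q$-factorial model $\mathcal W\to\mathcal Z$ that extracts exactly these divisors. We take it equivariant for the $\mathbb G_m$ that scales $\theta$ and $u'$ inversely. Its fibre $W_0$ over $\theta=0$ is normal and birational to $Z_0$.

Let $D$ be a component of $\mathcal E_i\cap W_0$. It is exceptional over $Z_0$. By log canonicity, it does not lie in the strict transform of $\mathcal B$. The relative form $u'^{Mc}(du'/u')\wedge\omega'$ has its divisor supported on that strict transform. Hence $D$ is crepant for the product.

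It remains to show that the divisors $\mathcal E_i|_{W_0}$ are linearly independent, since there are then at least $l$ such $D$. Suppose a combination of the $\mathcal E_i$ restricts to zero. The $\mathbb G_m$-action specializes every contracted curve over $\mathcal B$ into $W_0$. So the combination is numerically trivial over $\mathcal Z$, and it vanishes by the negativity lemma. ∎

We use two supplements.

**Passing to a faithful action.** Suppose $V$ is connected. Let $G_1\subset G$ be the kernel of the character on $\omega'$, and let $V'$ be the minimal resolution of $V/G_1$. Sectors of positive age give distinct integer-valued valuations of $\mathbb C(V)^G$, with log discrepancy $1-jc\in(0,1)$. By the first argument above, each of them comes from a fixed component on $V'$ of that age.

Let $\tau\ne1$ in $G/G_1=\mu_N$. A fixed curve has age below one for both $\tau$ and $\tau^{-1}$. An isolated fixed point has age below one for exactly one of them. Write $b_{\rm ev}$ for the number of isolated points plus twice the number of curves. Then
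$$\#\{\text{sectors of positive age}\}\le\tfrac12\sum_{1\ne\tau\in\mu_N}b_{\rm ev}(V'^\tau/\mu_N).\tag{8}$$

**Smith's inequality.** If $\tau\ne1$ has finite order on a smooth projective K3 or rational surface $V$, then
$$b_{\rm ev}(V^\tau)\le\chi(V).\tag{9}$$
Indeed, for a power of $\tau$ of prime order, Smith's inequality bounds the total Betti number of the fixed locus by $\chi(V)$. A nontrivial automorphism of a curve of genus $h$ has at most $2h+2$ fixed points, and (9) follows.

## 6. The local estimates

Call a fibre *special* in the following two cases.

- **(S1)** It has type I, and $c=1/30$, $1/42$ or $1/60$.
- **(S2)** It has type IIa, $c=1/6$, $R=E_8^2$, and $\sigma$ fixes $I$ pointwise.

**Proposition 6.1.**

1. *A fibre that is not special has $n-1\le220\,b$.*
2. *If $b<1/6$, then $n-1\le60\,b$. If $b\le2/35$, then $n=1$.*
3. *In case (S1), $n-1\le228$, $240$, $232$ respectively.*
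4. *Suppose $c=1/42$ and $n-1\ge230$. Then every root of $g$ has multiplicity at most $5$, and there is a vertex of type II\* at which $\bar g$ has a root of multiplicity $12$.*
5. *In case (S2), $\ell$ is an integer and $n-1=30\ell+52$.*

We prove this type by type. Put $\delta=1-c\le b$.

### Type I

**The case $\delta<1/6$.** Only vertices with $\alpha=1$ contribute. If $\delta=0$, then $n=1$. Otherwise the point $I$ lies inside an edge, and only the two ends of that edge can contribute. If both do, then $\delta\ge1/12$, because both slopes are at least $1/6$.

Fibres of an elliptic K3 surface have Euler number at most $20$. So $\nu\le20$ in every direction leading away from $I$. Where $p>0$ we have $\gamma\in\{0,6\}$, and (4) gives $p'\le28\alpha'$. Thus $p\le28\delta$ at a contributing vertex. Hence $n-1\le56\delta$, and $n=1$ if $\delta<1/14$.

**The case $\delta\ge1/6$ and $c>1/9$.** Lemma 5.1 and (9) give $n-1\le24\lfloor1/c\rfloor-1\le220\delta$.

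**The case $c\le1/9$.** Here $220\delta>195$. We apply (8) to the elliptic K3 surface $V'$. By (9), $n-1\le12(N-1)$. This suffices for $N\le18$; note that $N=18$ forces $c=1/18$.

Let $N\ge19$. We claim that the genera of the curves in the quotients $V'^\tau/\mu_N$ add up to at most $1$, and to $0$ if $N>24$.

A fixed smooth elliptic fibre has a rational quotient unless $\mu_N$ acts trivially on it. In that event the Weierstrass coefficients would be polynomials in $z^N$, hence constant, which is impossible.

Any other fixed curve of positive genus is horizontal. So $\tau$ lies in the subgroup $G_0$ that acts trivially on the $z$-line. There are three cases.

- If $|G_0|=4$ or $6$, the curve modulo $G_0$ has degree one over the line.
- If $|G_0|=3$, the curve is $x=0$, and the rotation of the line has order at least $7$. The quotient is a double cover of $\mathbb P^1$ with at most three branch points, so it is rational.
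- If $|G_0|=2$, the curve is $y=0$. The discriminant is a monomial times a polynomial of degree $i\le48/N$ in $z^{N/2}$. Riemann–Hurwitz bounds the genus of the quotient by $i/2$.

This proves the claim.

The group $H^2(V')$ contains every primitive $N$-th root of unity as an eigenvalue. By the Lefschetz formula, an element of order $l$ has a fixed locus of Euler number at most $24-\varphi(N)+\varphi(N)\mu(l)/\varphi(l)$, where $\mu$ is now the Möbius function. The number of pairs $(\tau,\tau')$ with $\tau\neq1$ that generate the subgroup of order $l$ is $J_2(l)-\varphi(l)$, where $J_2$ is Jordan's totient. Hence
$$\sum_{\tau\ne1}\chi(V'^\tau/\mu_N)=\frac1N\sum_{\tau\ne1,\ \tau'}\chi\big(V'^{\langle\tau,\tau'\rangle}\big)\le2\Phi(N),\tag{10}$$
where
$$2\Phi(N)=(24-\varphi(N))(N-1)+\prod_{\text{primes }l\mid N}(1-l).$$
So $n-1\le\Phi(N)$ if $N>24$, and $n-1\le\Phi(N)+1$ otherwise. The values for all $N\ge19$ with $\varphi(N)\le20$ are as follows.

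| $\varphi(N)$ | $N$ | $\Phi(N)$ |
|---|---|---|
| 8 | 20, 24, 30 | 154, 185, 228 |
| 10 | 22 | 152 |
| 12 | 21, 26, 28, 36, 42 | 126, 156, 165, 211, 240 |
| 16 | 32, 34, 40, 48, 60 | 123.5, 140, 158, 189, 232 |
| 18 | 19, 27, 38, 54 | 45, 77, 120, 160 |
| 20 | 25, 33, 44, 50, 66 | 46, 74, 91, 100, 120 |

Only $N=30,36,42,60$ give more than $195$. For these values, $c\le1/9$ forces $c=1/N$. Finally, $211<220\cdot35/36$. This proves parts 1–3 in type I.

**Proof of part 4.** Write the action of $\sigma$ on $V$ as $(x,y,z)\mapsto(\kappa^2x,\kappa^3y,\theta z)$. Then $\theta/\kappa$ has order $42$. A monomial $z^i$ of $\bar f$ satisfies $(\theta/\kappa)^4=\theta^{4-i}$. A monomial $z^j$ of $\bar g$ satisfies $(\theta/\kappa)^6=\theta^{6-j}$.

Suppose $\bar f\ne0$. Then $21$ divides the order of $\theta$, so $\bar f$ and $\bar g$ are monomials. Minimality at $0$ and $\infty$ makes $4-i$ and $6-j$ nonzero and of opposite signs. The order of $\theta$ divides $3|4-i|+2|6-j|\le24$. So both numbers equal $21$, and $|4-i|=3$. Then $(\theta/\kappa)^4$ has order $7$ rather than $21$, a contradiction.

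So $\bar f=0$, the order of $\theta$ is $7$, and we may write $\bar g=z^j(z^7+1)$ with $0\le j\le5$. Also $V'=\tilde V$.

If $1\le j\le4$, the zero section and the fibre components span a space of rank $8$. This space contains every class invariant under fibrewise inversion, which belongs to $\mu_{42}$. The Lefschetz number of $\sigma$ is then at least $1$ below the bound used in (10). This lowers the estimate for $n-1$ by $(J_2(42)-12)/84>13$, contrary to $n-1\ge230$.

So $j=0$ or $5$. The point $I$ has multiplicity $7$, and one direction along its edge has slope $1$. The vertex in that direction has $\alpha=1/42+i/7$ for some $1\le i\le6$. The table in §2 forces $i=1$ and $\alpha=1/6$. At this vertex the direction towards $I$ has slope $-1$, so $\gamma=24$. This proves part 4.

### Type II

Since $M$ is divisible by all the multiplicities, crepant valuations lift to divisors with $\operatorname{ord}u=1$. Their centres therefore avoid the double curves of the resolved model. We apply Lemma 5.1 to the complement of those curves. It consists of the two surfaces $V_i\setminus E$ and $M\ell-1$ middle $\mathbb G_m$-bundles over $E$. We count the sectors for each $j$.

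*Suppose $\sigma^j$ exchanges $V_0$ and $V_1$.* Only the central bundle can contain fixed points, and $\sigma^j$ inverts its fibres. There are at most $8$ fixed components.

*Suppose $\sigma^j$ preserves $V_0$, and $jc<1$.* Then $\sigma^j$ has between one and four fixed points on $E$. Let $f_j$ be the number of their $G$-orbits.

Over such a point, the $i$-th bundle has fibre coordinate $x/u^i$, for a local coordinate $x$ normal to $E$. The element $\sigma^j$ fixes this coordinate for $i$ in at most one residue class modulo $M/j$. So the middle bundles give at most $f_j(j\ell+1)$ sectors.

By (9), each $\tilde V_i\setminus E$ has at most $\chi(\tilde V_i)-1$ fixed components, because $\sigma^j$ has a fixed point on $E$. The two end surfaces thus give at most $22$ sectors.

*Suppose $jc=1$.* The sectors are the components fixed pointwise. There are at most $j\ell+1$ of them.

For $c\ne1/6$, adding up gives
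$$n-1\le h\ell+26\big(\lceil1/c\rceil-1\big).$$
Here $h=20$ for $c=1/4$, $h=1$ for $c=1$, and $h\le12$ otherwise. Since $\ell\le12.4\,d$ and $d\le1+c$, parts 1 and 2 follow in these cases.

Now let $c=1/6$. Then $d\le7/6$ and $220b=183\frac13+220d$. If $\sigma$ exchanges $V_0$ and $V_1$, the counts give $n-1\le24\ell+74\le298d+74\le220b$.

Otherwise $(f_1,\dots,f_5)=(1,2,2,2,1)$. The middle bundles and the case $j=6$ together give at most $30\ell+9$ sectors.

- In type IIb, $n-1\le30\ell+118\le276d+118\le220b$.
- In type IIa, the resolution of $V_i/G_1$ is again a rational elliptic surface. By (8) and (9), each end gives at most $30$ sectors of positive age. If $R\ne E_8^2$, then $n-1\le30\ell+68\le316d+68\le220b$.

**Proof of part 5.** One II\* fibre specializes into each $V_i$, so both are defined over $\mathbb C((t))$. Put them at $z=0$ and $z=\infty$. Then
$$f=f_4z^4,\qquad g=z^5(g_5+g_6z+g_7z^2).\tag{11}$$
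Since $\alpha=1/6$ on a segment of the axis from $0$ to $\infty$, we have
$$\operatorname{val}f_4\ge4,\qquad\operatorname{val}g_6=5,\qquad\ell=\operatorname{val}(g_5g_7)-10.$$
The ends of $I$ are vertices, and beyond them $\alpha$ has slope $1/6$ along the axis.

The three leading monomials of $g/(zt)^6$ have primitive exponent vectors. So the fibres of types IV\*, $\mathrm I_0^*$ and IV on the axis have monodromy of orders $2$, $3$ and $2$. A point of the axis with $m\alpha=i/6$ therefore contributes $9,5,3,2,1,1$ for $i=1,\dots,6$.

For each $i$, the segment $I$ has $\varphi(i)$ such points per unit length. So it contributes $30\ell+9$. Beyond each end there are $\varphi(i)$ such points for each $2\le i\le6$, and they contribute $21$.

A point of multiplicity $m$ off the axis lies at distance at least $1/m$ from it. So directions of slope $1$ contribute nothing. The only other directions lead from the ends of $I$ towards the two simple roots of $g$, with slope $5/6$. Each gives one vertex, of type $\mathrm I_0$. Thus $n=30\ell+9+42+2$.

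### Type III

**The case $c=1$.** Only vertices in $I$ contribute, so
$$n-1\le\mathcal A+P+L\le41.25\,d^2+51d.$$
Also $n\ge2$ requires $L\ge1$ or $P\ge2$, hence $d>2/35$. This gives parts 1 and 2.

**The case $c=1/2$.** The contributing points are the vertices with $\alpha\le1$ and the points of $I$ of multiplicity two. At interior points of $I$, all directions leaving $I$ have slope $1$.

*Suppose $\sigma$ reverses $I$.* The midpoint of $I$ is then the midpoint of an edge. The two ends of that edge are the only contributing vertices. By (4) they give at most $2P+14$. The points of multiplicity two, taken modulo $\sigma$, give at most $2\mathcal A+2P+1$. So $n\le2\mathcal A+4P+15$.

*Suppose $\sigma$ fixes $I$ pointwise.* A vertex in $I$ gives at most $p+5$.

A point of multiplicity two in $I$ has type $\mathrm I_{2p}$, and this fibre is non-split when $p>0$. At an end of $I$, this holds because $q$ has a simple root. In the interior, $g/f$ has leading term a constant times $tz^2$, and $t$ is not a square in the completion at a Galois-fixed point. So such a point gives at most $p+1$. Altogether $I$ gives at most $2\mathcal A+P+6L+5$.

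Beyond an end of $I$, the values of $\gamma$ add up to at most $12$. A full edge leading to a contributing vertex must start with $\gamma\ge6$. So beyond each end there are two possibilities.

- The contributing vertices form one chain, with distinct values of $\alpha$ in $\{\frac23,\frac34,\frac56,1\}$.
- There are exactly two of them. Both have $\alpha=1$ and are joined to the end of $I$ by edges of slope $1/2$. If $p>0$ at such a vertex, then $q$ has a triple root there, so the fibre is non-split.

At a vertex with $\alpha=1$, formula (4) gives $p\le P+\nu$, where $\nu$ belongs to the last edge or partial edge leading to it. These values of $\nu$ add up to at most $24$. So the vertices off $I$ give at most $2P+24+14$. Thus $n\le2\mathcal A+3P+6L+43$.

By Lemma 4.1, $L<16d$, $P<35d$ and $LP\le82.5d^2$. Either $L\le5.8d$ or $P\le14.3d$, so $3P+6L\le140d$. In both cases, therefore,
$$n-1\le82.5\,d^2+140d+42\le110+220d=220b\qquad(0\le d\le3/2).$$
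This completes the proof of Proposition 6.1. ∎

## 7. The bound on $h^{1,1}$

**Proposition 7.1.** *Suppose $\rho(J)>480$. Then, for a suitable ruling of a good model of $S$, the surface $Y$ is given by $(\star)$. Moreover $n_s=1$ for $s\ne0$, and $\rho(J)=491$.*

*Proof.* We combine (3), (6) and Proposition 6.1. If there is no special fibre, then $\rho(J)\le21+440$.

There are at most two special fibres, since each has $b\ge5/6$. A fibre of kind (S1) forces $\rho(\bar Y)\le14$, $10$ or $6$, for $N=30$, $42$ or $60$ respectively. So the two kinds never occur together.

*One fibre of kind (S1).* Then
$$\rho(J)\le23-\varphi(N)+\Phi(N)+220(1+1/N)<477.$$

*Two fibres of kind (S1).* For $(N,N')=(30,30)$, we get $\rho(J)\le15+456+4$. For the other pairs, the remaining shares add up to at most $2/35$, so all other fibres have $n_s=1$. The pairs $(30,42)$, $(30,60)$, $(42,60)$ and $(60,60)$ give at most $479$, $467$, $479$ and $471$.

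This leaves the pair $(42,42)$, where both fibres must have $n-1\ge230$. Here $\rho(\bar Y)\le10$, so Lemma 3.1 did not change the elliptic fibration. Choose a good model $\mathbb F_e$ whose two corresponding fibres $F_1,F_2$ are the vertices from Proposition 6.1(4). Then $\operatorname{div}g=5F_1+5F_2+D$, and $D$ meets each $F_i$ in a single point.

Suppose $e>0$. Let $C$ be the negative section, and let $i\le5$ be its multiplicity in $D$. Then
$$(D-iC)\cdot C=2-(6-i)e\le1.$$
If $i=0$, this number is negative, which is impossible. If $i>0$, then $C$ and $D-iC$ meet on both $F_1$ and $F_2$, so the number is at least $2$. Hence $e=0$.

Now use the other ruling of $\mathbb F_0$. Its K3 surface has two II\* fibres, so $\rho(\bar Y)\ge18$, and no fibre of kind (S1) occurs. We are thus reduced to fibres of kind (S2). For these, $k=372$ and $\rho(Y)\le\rho(\bar Y)=18$.

*Two fibres of kind (S2).* Then $\rho(J)\le19+104+372/3$.

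*One fibre of kind (S2).* Put it at $t=0$. The other shares add up to at most $7/6-\ell/12.4$, so $\ell\le14$.

- If $\ell\le12$, then $\rho(J)\le71+30\ell+220(7/6-\ell/12.4)<475$.
- If $\ell=13$, the other shares add up to less than $0.12$, so $\rho(J)\le461+7$.
- If $\ell=14$, they add up to less than $2/35$, so $n_s=1$ for $s\neq0$ and $\rho(J)=473+\rho(Y)$.

So $\ell=14$. Write $Y$ in the form (11), over a quadratic extension if the two II\* fibres are conjugate. The quantities $f_4$, $g_6$ and $g_5g_7$ are unchanged by rescaling or inverting $z$. They define rational sections of $\mathcal O(8)$, $\mathcal O(12)$ and $\mathcal O(24)$. At every point of $\mathbb P^1$,
$$1-c=\min\big(\operatorname{val}f_4/4,\ \operatorname{val}g_6/6,\ \operatorname{val}(g_5g_7)/12\big).$$
So the three sections are regular. The section $g_5g_7$ vanishes to order $24$ at $0$, hence nowhere else.

At any $s\neq0$ we then have $c=1$, and $I$ is a single point of the axis. This point is a vertex, because $n_s\geq1$. So the local Galois group does not exchange the two II\* fibres. The same holds at $0$ by (S2). Since $\mathbb P^1$ is simply connected, both fibres are defined over $\mathbb C(t)$.

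Thus $\rho(Y)=18$ and $\rho(J)=491$. Rescaling $z$ gives $(\star)$. ∎

With Lemma 2.1, this proves $h^{1,1}(X)\le491$.

## 8. The extremal case

Suppose $h^{1,1}(X)>480$. Then Proposition 7.1 applies.

**Step 1: there are no horizontal multiple fibres.** We have $\operatorname{Pic}\bar Y=II_{1,17}$. By (B), $\bar Y$ has exactly two elliptic fibrations. One is given by $z$. The other is given by $\zeta=x/z^2$, with equation
$$\eta^2=z^3+Qz^2+t^{24}z,\qquad Q=\zeta^3+t^4F\zeta+t^5H.$$
The Jacobian of $X$ is one of these two. Since $n_s=1$ for $s\ne0$, the surface $B_{\max}$ is obtained from $\mathbb F_{12}$ or $\mathbb F_4$, respectively, by blowing up over $t=0$.

We claim that every horizontal curve $w\subset B_{\max}$ with $a(w)=1$ satisfies $-K\cdot w\ge2$.

In the first case, the form $dz\wedge dt/zt$ has no zeros on $B_{\max}$. It has simple poles along the two II\* sections, the fibre $t=\infty$, and the curves on the axis. If $-K\cdot w\le1$, then $w$ is a section that meets no pole other than $t=\infty$. So $z/t^{12}$ is constant on $w$. But then $w$ meets the axis curve $r=12$, a contradiction.

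In the second case, the differences of the three roots of $Q$ have valuation $5/3$. So a disc with $r\ge5/3$ has
$$\alpha\ge1+r-v_\xi(Q)/2\ge r/2-2/3.$$
Thus $m\alpha\le1$ implies $m(r-3)\le1$. This says that $d\zeta\wedge dt/t^4$ has no zeros on $B_{\max}$. That form has a double pole along $t=\infty$, and its only horizontal pole is the additive curve $\zeta=\infty$. The claim follows.

By adjunction, these curves have $w^2\ge0$. The same is true of the fibres $t=t_0\neq0$. None of them is contracted in $S$, so $X$ has divisors over them, and they have $\mu=1$.

**Step 2: $X$ has a rational section.** Over $\overline{\mathbb C(t)}$, the torsor $X$ now defines a Galois-invariant class in the Tate–Shafarevich group of $\bar Y$. This group is $\operatorname{Br}\bar Y=\operatorname{Hom}(T,\mathbb Q/\mathbb Z)$, where $T$ is the transcendental lattice, of rank four.

The monodromy at $0$ acts on $T$ with characteristic polynomial $(x^2-x+1)^2$. Its value at $x=1$ is $1$, so the only invariant class is zero.

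The torsor therefore comes from $H^1(\operatorname{Gal},\operatorname{MW}(\bar Y))$. The Mordell–Weil group is $0$ in the first case and $\mathbb Z/2$ in the second. A nonzero class would be a double cover of $\mathbb P^1$, branched at some $t_0\ne0$. The elliptic curve has good reduction along $t=t_0$, so the twist would have a double fibre there. This contradicts Step 1. Hence $X$ is birational to $(\star)$, and $h^{1,1}(X)=491$.

**Step 3: $h^{2,1}(X)=11$.** Join the Weierstrass model of $X$ to a very general member of $(\star)$ by a one-parameter family. Its total space has canonical singularities. After a finite base change, all divisor classes of a minimal model of the geometric generic fibre are defined over the function field of the base.

Take a $\mathbb Q$-factorial terminalization of the total space. By inversion of adjunction, its special fibre is a normal crepant model of the Weierstrass model. By specialization of line bundles, its Picard number is at least $491$. Any $\mathbb Q$-factorial terminalization of this fibre has Picard number exactly $491$. So the fibre is itself $\mathbb Q$-factorial and terminal.

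It is therefore connected to $X$ by flops. Hence it is smooth and has the same Hodge numbers as $X$ [Ko1]. The general fibre has Hodge numbers $(491,11)$, and so does $X$.

Finally, if $h^{1,1}(X)\le480$, then $\chi(X)\le960$. Otherwise $\chi(X)=2(491-11)=960$. Together with Proposition 2.2, this proves the Theorem. ∎

## References

- [ABE] V. Alexeev, A. Brunyate, P. Engel, *Compactifications of moduli of elliptic K3 surfaces: stable pair and toroidal*, Geom. Topol. 26 (2022).
- [AM] P. Aspinwall, D. Morrison, *Point-like instantons on K3 orbifolds*, Nucl. Phys. B 503 (1997).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BKPS] R. Borcherds, L. Katzarkov, T. Pantev, N. Shepherd-Barron, *Families of K3 surfaces*, J. Algebraic Geom. 7 (1998).
- [BL] C. Birkar, S.-J. Lee, *A Picard rank bound for base surfaces of elliptic Calabi–Yau 3-folds*, arXiv:2507.06317.
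- [BLvL] M. Bright, A. Logan, R. van Luijk, *Finiteness results for K3 surfaces over arbitrary fields*, Eur. J. Math. 6 (2020).
- [Bo] R. Borcherds, *Automorphic forms on $O_{s+2,2}(\mathbb R)$ and infinite products*, Invent. Math. 120 (1995).
- [CDW] A. Clingher, R. Donagi, M. Wijnholt, *The Sen limit*, Adv. Theor. Math. Phys. 18 (2014).
- [CPR] P. Candelas, E. Perevalov, G. Rajesh, *Toric geometry and enhanced gauge symmetry of F-theory/heterotic vacua*, Nucl. Phys. B 507 (1997).
- [EFGMS] P. Engel, S. Filipazzi, F. Greer, M. Mauri, R. Svaldi, *Boundedness of some fibered K-trivial varieties*, arXiv:2507.00973.
- [FHS] S. Filipazzi, C. Hacon, R. Svaldi, *Boundedness of elliptic Calabi–Yau threefolds*, arXiv:2112.01352.
- [FS] R. Friedman, F. Scattone, *Type III degenerations of K3 surfaces*, Invent. Math. 83 (1986).
- [G1] A. Grassi, *On minimal models of elliptic threefolds*, Math. Ann. 290 (1991).
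- [G2] A. Grassi, *The singularities of the parameter surface of a minimal elliptic threefold*, arXiv preprint (1992).
- [GMPSW] A. Grassi, R. Miranda, K. Paranjape, V. Srinivas, T. Weigand, *Bounds on the Mordell–Weil rank of elliptic fibrations*, arXiv:2603.24666.
- [Gr] M. Gross, *A finiteness theorem for elliptic Calabi–Yau threefolds*, Duke Math. J. 74 (1994).
- [IR] Y. Ito, M. Reid, *The McKay correspondence for finite subgroups of SL(3,C)*, in Higher-dimensional complex varieties, de Gruyter (1996).
- [Ko1] J. Kollár, *Flops*, Nagoya Math. J. 113 (1989).
- [Ko2] J. Kollár, *Deformations of elliptic Calabi–Yau manifolds*, in Recent advances in algebraic geometry, Cambridge (2015).
- [KS] M. Kreuzer, H. Skarke, *Complete classification of reflexive polyhedra in four dimensions*, Adv. Theor. Math. Phys. 4 (2000).
- [KVX] H.-C. Kim, C. Vafa, K. Xu, *Finite landscape of 6d N=(1,0) supergravity*, arXiv:2411.19155.
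- [L] S.-J. Lee, *Explicit bounds in elliptic Calabi–Yau threefolds: dialogues between physics and geometry*, arXiv:2611.37923.
- [T] W. Taylor, *On the Hodge structure of elliptically fibered Calabi–Yau threefolds*, arXiv:1205.0952.
- [V] E. Vinberg, *Some arithmetical discrete groups in Lobachevskii spaces*, in Discrete subgroups of Lie groups and applications to moduli, Oxford (1975).
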